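\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\FS}{\omega_{FS}}

\title{Minimal spheres and non-isotopic symplectic forms in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
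We exhibit Fano threefolds with infinitely many monotone symplectic forms which are deformation equivalent but pairwise non-isotopic. Six is the least dimension in which this can happen. Every closed symplectic manifold of dimension at least six acquires infinitely many cohomologous, deformation equivalent, non-isotopic forms after blowing up two curves. On a rational threefold we also find infinitely many cohomologous, deformation equivalent forms no two of which are related by any diffeomorphism. The proofs play relations in the cohomology ring against families of holomorphic spheres of minimal area.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One would like to know how much of a symplectic form on a closed manifold is remembered by its cohomology class and its deformation class. Call two forms \emph{deformation equivalent} if a path of symplectic forms joins them, and \emph{isotopic} if the path can be chosen in a fixed cohomology class. By Moser's theorem, isotopic forms differ by a diffeomorphism isotopic to the identity. Forms which differ by an arbitrary diffeomorphism are \emph{symplectomorphic}.

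McDuff \cite{McD87} found cohomologous, deformation equivalent forms on $S^2\times S^2\times T^2$ which are not isotopic, and blew up to get non-symplectomorphic ones in dimension eight. Her examples rely on the fundamental group. Seidel \cite{SeFlux} later used Fukaya categories to distinguish deformation equivalent forms on certain blow-ups of large dimension. Recently Smith and Ward \cite{SW} found infinite non-isotopic families which are simply-connected and monotone. Their smallest example is the eight-manifold $S^2\times Y$, with $Y$ a cubic threefold, and their forms are all symplectomorphic.

This note determines the least dimension for monotone examples, shows that non-isotopic forms occur after blowing up any manifold of dimension at least six, and gives an infinite non-symplectomorphic family on a simply-connected six-manifold.

\begin{thm}\label{thm:fano}
Let $X$ be one of the following Fano threefolds:
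\begin{enumerate}
\item[(a)] the blow-up of a smooth cubic threefold along a general plane section;
\item[(b)] the blow-up of $\CP^3$ along an elliptic quartic curve and a line disjoint from it.
\end{enumerate}
Let $\omega$ be a K\"ahler form in the class $c_1(X)$. There is a diffeomorphism $f$, acting trivially on integral cohomology, such that the monotone forms $(f^k)^*\omega$, $k\in\bZ$, are deformation equivalent and pairwise non-isotopic.
\end{thm}

The dimension is optimal. A monotone four-manifold is a rational surface \cite{OO}, and there cohomologous deformation equivalent forms are isotopic \cite{McD98}. Case (a) also has the least possible second Betti number, namely two: when $b_2=1$, any deformation can be rescaled to an isotopy.

\begin{thm}\label{thm:all}
Every closed connected symplectic manifold of dimension at least six contains two disjoint symplectic surfaces whose blow-up carries infinitely many cohomologous, deformation equivalent, pairwise non-isotopic symplectic forms.
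\end{thm}

The forms in these two theorems are again pullbacks of a single form. Those in the next are not.

\begin{thm}\label{thm:nonsymp}
Let $B$ be a rational elliptic surface, $T\subset B$ a smooth fibre, and $X$ the blow-up of $B\times\CP^1$ along $T\times\{x_1,x_2,x_3\}$. The simply-connected six-manifold $X$ carries infinitely many cohomologous, pairwise non-symplectomorphic symplectic forms, all deformation equivalent to a K\"ahler form. Only finitely many of them are K\"ahler for any complex structure.
\end{thm}

Two questions are not settled here. The first is the four-dimensional case without monotonicity. Cohomologous non-isotopic forms are known on irrational ruled surfaces \cite{LW} and on the four-torus \cite{T4}, but we know of none within one deformation class. The second is whether the forms in Theorem \ref{thm:nonsymp} can be made monotone in dimension six; see Remark \ref{rmk:limit}.

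The method starts from a simple observation. A degree two class which vanishes on a holomorphic sphere of minimal area becomes, on the universal curve, a pullback from the moduli space. Every polynomial in such classes therefore has fibre integral zero. This remains true in a symplectic mapping torus, and so constrains the way a symplectomorphism can twist a relation in the cohomology ring. The twisting is measured by a Johnson-type invariant, of the kind that comes from Sullivan's theory \cite{Su} and is used in \cite{KS}. Moving the centre of a small blow-up around a loop violates the constraint, which gives Theorems \ref{thm:fano} and \ref{thm:all}. The diffeomorphisms obtained in this way are fragile in the sense of Seidel \cite{Se4d}, whose study of squared Dehn twists through holomorphic spheres in mapping tori is a precursor of the argument.

For Theorem \ref{thm:nonsymp} we extend the fibrewise Hopf invariant of \cite{McD87,SW} to a relation $b^2=c^2$. For a single family of spheres the result depends on a choice, which diffeomorphisms can change. We use two families for which the dependence cancels. The difference is an invariant of the symplectic manifold, and on a conic bundle it recovers a linking number of the components of the discriminant. The discriminants we use are braided tori, as in the work of Fintushel and Stern \cite{FS}.

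\section{Families of minimal spheres}

Cohomology has real coefficients unless stated otherwise. In this section $(X,\omega)$ is a closed connected symplectic manifold of dimension $2n\geq 6$, and $[\omega]$ is integral.

\subsection{Minimal classes}

Call $A\in H_2(X;\bZ)$ \emph{minimal} if $\omega(A)=1$ and $c_1(A)=n-2$. Let $J$ be an almost complex structure tamed by $\omega$. Every non-constant $J$-sphere has area at least one. Hence spheres in class $A$ are simple and cannot bubble, and the following standard facts apply \cite[Chapters 3 and 5]{MS2}.

For regular $J$, the space $\cM_A$ of unparametrised $J$-spheres in class $A$ is a closed oriented manifold of dimension $4n-10$. It carries an oriented sphere bundle $\pi:\cE_A\to\cM_A$ and an evaluation map $\ev:\cE_A\to X$. Regular $J$ are generic, and a generic path between two of them gives a compact oriented cobordism over which $\pi$ and $\ev$ extend. If $J$ is integrable near the image of $u$, then $u$ is regular when $H^1(u^*TX)=0$, and the orientation is the complex one.

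Put $\kappa_A=\pi_!\ev^*$. By cobordism invariance, the skew form
\[
Q_A(\zeta,\zeta')=\int_{\cM_A}\kappa_A(\zeta)\,\kappa_A(\zeta'),\qquad \zeta,\zeta'\in H^{2n-3}(X),
\]
does not depend on $J$. When $n=3$, neither does the class $D_A\in H^2(X)$ dual to $\ev_*[\cE_A]$.

We will use the following consequence of the Gysin sequence. For an oriented sphere bundle $\pi:\cE\to\cN$, the map $\pi^*$ is bijective on $H^1$ and injective on $H^2$. Its image in $H^2(\cE)$ consists of the classes of degree zero on every fibre.

\subsection{Relations in a mapping torus}

Let $f$ be a diffeomorphism of $X$ acting trivially on cohomology, and let $X_f\to S^1$ be its mapping torus. Write $\theta$ for the pullback of the generator of $H^1(S^1)$. The Wang sequence is
\[
0\to H^{i-1}(X)\xrightarrow{\ \theta\cdot\ }H^i(X_f)\to H^i(X)\to0.
\]
Suppose that $b_1,\dots,b_r\in H^2(X)$ satisfy a relation $P(b_1,\dots,b_r)=0$, where $P$ is a homogeneous polynomial of degree $n-1$. Choose lifts $\tilde b_i\in H^2(X_f)$. There is then a unique $\tau\in H^{2n-3}(X)$ with
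\begin{equation}\label{eq:tau}
P(\tilde b_1,\dots,\tilde b_r)=\theta\cdot\tau .
\end{equation}

\begin{prop}\label{prop:obstruction}
Let $A$ be a minimal class on which all the $b_i$ vanish. If $f$ is isotopic to a symplectomorphism, then $\tau\in\ker Q_A$.
\end{prop}

\begin{proof}
An isotopy identifies the mapping tori, so we may assume $f$ is symplectic. Choose a regular $J$ and a generic path from $J$ to $f^*J$, constant near its ends. The map $f$ identifies the two ends of the resulting cobordism. Gluing them gives a closed oriented manifold $\cN$ with a map to $S^1$, having $\cM_A$ as a regular fibre. It carries a sphere bundle $\pi:\cE\to\cN$ and a map $\ev:\cE\to X_f$ over $S^1$. Write $\kappa=\pi_!\ev^*$.

Since $b_i(A)=0$, we have $\ev^*\tilde b_i=\pi^*\beta_i$ for some $\beta_i\in H^2(\cN)$. Therefore
\[
\kappa\bigl(P(\tilde b_1,\dots,\tilde b_r)\bigr)=\pi_!\pi^*P(\beta_1,\dots,\beta_r)=0.
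\]
Let $\zeta\in H^{2n-3}(X)$, and lift $\tau$ and $\zeta$ to classes $\tilde\tau,\tilde\zeta$ on $X_f$. By \eqref{eq:tau}, $\theta\,\kappa(\tilde\tau)=0$. As $\theta$ is dual to the fibre $\cM_A\subset\cN$,
\[
0=\int_{\cN}\theta\,\kappa(\tilde\tau)\,\kappa(\tilde\zeta)=\pm Q_A(\tau,\zeta). \qedhere
\]
\end{proof}

\subsection{Comparing two Hopf classes}

Now let $n=3$. Suppose $b,c\in H^2(X)$ vanish on $A$ and satisfy $b^2=c^2$. Choose closed forms $\hat b,\hat c$ representing them, and a three-form $\eta$ with $d\eta=\hat b^2-\hat c^2$.

Consider any family $\pi:\cE\to\cN$, $\ev:\cE\to X$ of spheres in class $A$. We can write
\[
\ev^*\hat b=\pi^*\beta+d\rho,\qquad \ev^*\hat c=\pi^*\beta'+d\rho',
\]
with $\beta,\beta'$ closed. Following Whitehead's integral formula for the Hopf invariant \cite{Wh}, set
\begin{equation}\label{eq:hopf}
\mathfrak h=\pi_!\bigl(\ev^*\eta-\rho\wedge d\rho+\rho'\wedge d\rho'\bigr)\in\Omega^1(\cN).
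\end{equation}
If $\hat b$ is pulled back by a map $X\to S^2$, and $\hat c$ and $\eta$ are zero, this is a multiple of the class of \cite{McD87,SW}.

\begin{lem}\label{lem:hopf}
The form $\mathfrak h$ is closed, and its class has the following properties.
\begin{enumerate}
\item It does not depend on $\beta,\rho,\beta',\rho'$.
\item It is unchanged if $(\hat b,\eta)$ is replaced by $(\hat b+d\lambda,\ \eta+2\lambda\wedge\hat b+\lambda\wedge d\lambda)$. The same holds for $\hat c$, with the opposite sign in the correction to $\eta$.
\item Adding a closed form $\zeta_0$ to $\eta$ adds $\pi_!\ev^*[\zeta_0]$ to it.
\end{enumerate}
\end{lem}

\begin{proof}
The fibre integral $\pi_!$ commutes with $d$ and vanishes on one-forms. So it annihilates $\pi^*\alpha$, $\pi^*\alpha\wedge\rho$ and $\pi^*\alpha\wedge d\rho$, for any form $\alpha$ on $\cN$ and any one-form $\rho$ on $\cE$. In particular it annihilates
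\[
\ev^*\hat b^2-(d\rho)^2=\pi^*\beta^2+2\pi^*\beta\wedge d\rho .
\]
The same holds for $\hat c$, so $\mathfrak h$ is closed.

For (1), the Gysin sequence shows that any other choice of $\rho$ has the form $\rho+\pi^*\alpha+du$. This changes $\rho\wedge d\rho$ by
\[
\pi^*\alpha\wedge(d\rho+\pi^*d\alpha)+\rho\wedge\pi^*d\alpha+d\bigl(u\,(d\rho+\pi^*d\alpha)\bigr),
\]
whose fibre integral is exact. For (2), put $\mu=\ev^*\lambda$ and replace $\rho$ by $\rho+\mu$. The integrand in \eqref{eq:hopf} changes by $2\mu\wedge\pi^*\beta+d(\rho\wedge\mu)$, whose fibre integral is again exact. Part (3) is immediate.
\end{proof}

For $A$ minimal, write $\mathfrak h_A\in H^1(\cM_A)$ for this class, and put
\[
I_A(\zeta)=\int_{\cM_A}\mathfrak h_A\,\kappa_A(\zeta),\qquad\zeta\in H^3(X).
\]
Both factors extend over cobordisms, so $I_A$ does not depend on $J$. It does depend on $\eta$: adding $\zeta_0$ to $\eta$ adds $Q_A(\zeta_0,\cdot)$ to $I_A$.

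\begin{defn}
A quadruple $\mathbf A=(A,A',A_2,A_3)$ of minimal classes is \emph{admissible} if $Q_A=Q_{A'}\neq0$, and if the classes $b=D_{A_2}$ and $c=D_{A_3}$ are non-zero, vanish on $A$ and $A'$, and satisfy $b^2=c^2$. In that case, using the same $\hat b,\hat c,\eta$ for $A$ and $A'$, set
\[
G(\mathbf A)=\{I_A(\zeta)-I_{A'}(\zeta)\ :\ \zeta\in H^3(X;\bZ)\}\subset\bR .
\]
Let $\cG(X,\omega)$ be the set of all the subgroups $G(\mathbf A)$.
\end{defn}

\begin{prop}\label{prop:invariant}
The set $\cG(X,\omega)$ is finite, and depends only on the symplectomorphism type of $(X,\omega)$.
\end{prop}

\begin{proof}
Since $Q_A=Q_{A'}$, the difference $I_A-I_{A'}$ does not depend on $\eta$. By Lemma \ref{lem:hopf}(2), it does not depend on $\hat b$ or $\hat c$ either. So $G(\mathbf A)$ is determined by $\omega$ and $\mathbf A$, and is preserved by symplectomorphisms.

Fix a $J$ which is regular for all minimal classes. Each member of an admissible quadruple has $Q\neq0$ or $D\neq0$, so is represented by a $J$-sphere of area one. By Gromov compactness there are only finitely many such classes.
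\end{proof}

\section{The main examples}

\subsection{Blowing up a moving curve}\label{sec:moving}

Let $(M,\omega_M)$ be a closed symplectic manifold of dimension $2n\geq6$. By a \emph{curve} we mean a closed connected embedded symplectic surface. Given a curve $C$, choose a tame almost complex structure on $M$ which is integrable near $C$ and makes $C$ holomorphic. Let $q:X\to M$ be the resulting blow-up and $J$ its almost complex structure. We write $E$ both for the exceptional divisor and for its dual class.

There is a closed $(1,1)$-form $\beta$ in the class $-E$, supported near $E$ and positive on the fibres of $E\to C$. For small $\epsilon>0$ the form $q^*\omega_M+\epsilon\beta$ tames $J$. This is the symplectic blow-up of small size. Its deformation class does not depend on the choices, and the construction works over any compact space of parameters \cite{McD84}, \cite[Section 7.1]{MS1}. The forms taming $J$ make up a convex set, so they all lie in this deformation class.

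We will use Gromov's h-principle \cite[3.4.2]{Gr}, see also \cite{EM}, in the following form. Let $(C,\sigma)$ be a closed connected symplectic surface. Consider pairs $(u,F)$, where $u:C\to M$ has area $\int_C\sigma$ and $F:TC\to u^*TM$ is a symplectic bundle injection. Then $u\mapsto(u,du)$ is a weak homotopy equivalence from the space of immersions with $u^*\omega_M=\sigma$ to the space of such pairs.

\begin{lem}\label{lem:loops}
\begin{enumerate}
\item Any map $u:C\to M$ of positive area is homotopic to the embedding of a curve. Two such curves can be taken disjoint.
\item Let $C\subset M$ be a curve and $w\in H_3(M;\bZ)$ a spherical class. There is a loop of embeddings $u_t:C\to M$ with symplectic images, based at the inclusion, such that the map $C\times S^1\to M$ represents $w$.
\end{enumerate}
\end{lem}

\begin{proof}
For (2), begin with the constant loop and alter it in a small ball in $C\times S^1$ by a sphere representing $w$. In both cases we must find the injections $F$. These are sections of a bundle with fibre $Sp(2n,\bR)/Sp(2n-2,\bR)\simeq S^{2n-1}$, over a complex of dimension at most three. So they exist, and in (2) they can be chosen to extend the given one at $t=0$.

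The h-principle now gives an immersion in (1), and a based loop of immersions in (2). Since $2+2+1<2n$, a small perturbation removes all double points and intersections. Being symplectic is an open condition.
\end{proof}

\begin{prop}\label{prop:twist}
Let $q:X\to M$ be the blow-up along a curve $C$. Let $\omega$ be an integral symplectic form taming $J$, and $A$ a minimal class. Assume the following.
\begin{enumerate}
\item[(i)] There are classes $b_i=q^*a_i+m_iE$ vanishing on $A$, and a homogeneous polynomial $P$ of degree $n-1$, with $P(b_1,\dots,b_r)=0$ and $P(m_1,\dots,m_r)\neq0$.
\item[(ii)] There is a spherical class $w\in H_3(M;\bZ)$ with $\PD(w)\notin q_!(\ker Q_A)$.
\end{enumerate}
Then $X$ has a diffeomorphism $f$, acting trivially on integral cohomology, for which the forms $(f^k)^*\omega$ are deformation equivalent and pairwise non-isotopic.
\end{prop}

\begin{proof}
Take a loop $u_t$ sweeping out $w$, and blow up $M\times S^1$ along the graph $\Gamma\cong C\times S^1$ of the loop. The result is a bundle over $S^1$ with fibre $X$. Let $f$ be its monodromy, and write $q:X_f\to M\times S^1$ for the blow-down and $\tilde E$ for the exceptional class.

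The fibres of $X_f$ carry a smooth family of small blow-up forms. So $f$ preserves their deformation class, which contains $\omega$. The integral cohomology of $X$ is spanned by pullbacks from $M$ and by pushforwards from $E$ of products of classes on $C$ with powers of $E|_E$. All of these extend over $X_f$, so $f$ acts trivially on cohomology.

Use the lifts $\tilde b_i=q^*a_i+m_i\tilde E$ in \eqref{eq:tau}. The centre $\Gamma$ has complex codimension $n-1$. Hence $q_!\tilde E^j=0$ for $1\leq j\leq n-2$, and $q_!\tilde E^{n-1}=(-1)^n\PD[\Gamma]$. The projection formula gives
\[
\theta\cdot q_!\tau=P(a_1,\dots,a_r)+(-1)^nP(m_1,\dots,m_r)\,\PD[\Gamma].
\]
The K\"unneth decomposition of $\PD[\Gamma]$ is $\PD[C]\pm\theta\cdot\PD(w)$. Comparing coefficients of $\theta$,
\[
q_!\tau=\pm P(m_1,\dots,m_r)\,\PD(w).
\]
So $\tau\notin\ker Q_A$. By Proposition \ref{prop:obstruction}, $f$ is not isotopic to a symplectomorphism of $\omega$.

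For $k\neq0$, the power $f^k$ is the monodromy of the loop traversed $k$ times, which sweeps out $kw$. The same conclusion therefore holds for $f^k$. If $(f^k)^*\omega$ and $(f^l)^*\omega$ were isotopic, Moser's theorem would make $f^{k-l}$ isotopic to a symplectomorphism. Hence $k=l$.
\end{proof}

\subsection{Two families of lines}

We verify the hypotheses of Proposition \ref{prop:twist} in two settings. In the first, $C_1$ and $C_2$ are disjoint curves in a closed symplectic manifold $M_0$ of dimension $2n\geq6$. Choose a tame almost complex structure $J_0$ which is integrable near both and makes them holomorphic. Let $M$ be the blow-up along $C_1$, and $q:X\to M$ the further blow-up along $C_2$. Write $E_1,E_2$ for the exceptional divisors, and $A$ for the class of a line in a fibre of $E_1\to C_1$.

\begin{lem}\label{lem:exceptional}
Suppose that $\PD[C_2]=a^{n-1}$ for some $a\in H^2(M_0)$ with $a^n\neq0$. Suppose also that $C_1$ contains a non-separating simple loop $\gamma$ which is null-homotopic in $M_0$. If $\omega$ is an integral symplectic form taming $J$ with $\omega(A)=1$, then $A$ is minimal and conditions (i) and (ii) hold for $C=C_2$.
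\end{lem}

\begin{proof}
We have $c_1(A)=n-2$, so $A$ is minimal. The classes $a$ and $E_2$ vanish on $A$. The kernel of $q_!$ on $H^{2n-2}(X)$ is one-dimensional. It contains $E_2^{n-1}-(-1)^na^{n-1}$, and it contains $aE_2^{n-2}$, which is non-zero because $a(C_2)\neq0$. So for some $\mu\in\bR$,
\[
E_2^{n-1}-(-1)^na^{n-1}-\mu\,aE_2^{n-2}=0 .
\]
The coefficient of $E_2^{n-1}$ is one, which proves (i).

A $J$-sphere in class $A$ projects to a null-homologous $J_0$-sphere, which is constant. Hence it is a line in a fibre of $E_1$. Along such a line, $TX$ is an iterated extension of $\cO(2)$, $\cO$, $\cO(-1)$ and $n-3$ copies of $\cO(1)$, so the line is regular. Thus $\cM_A$ is the bundle over $C_1$ of Grassmannians of lines in $\CP^{n-2}$.

Put $\xi=-E_1|_{E_1}$. Any $\zeta\in H^{2n-3}(X)$ restricts on $E_1$ to $\alpha\,\xi^{n-2}$, for a unique $\alpha\in H^1(C_1)$. Every $\alpha$ occurs, as one sees by pushing $\alpha\,\xi^{n-3}$ forward from $E_1$. There is one line through two points of $\CP^{n-2}$, so
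\[
Q_A(\zeta,\zeta')=\int_{C_1}\alpha\,\alpha' .
\]
Therefore $\ker Q_A$ consists of the classes which vanish on $E_1$. Since $q$ is a diffeomorphism near $E_1$, the classes in $q_!(\ker Q_A)$ also vanish on $E_1$.

Let $w\in H_3(M;\bZ)$ be the class of a copy of $S^1\times S^2$ in $E_1$, formed by a family of lines over $\gamma$. The restriction of $\PD(w)$ to $E_1$ is $\pm\PD_{C_1}[\gamma]\,\xi^{n-2}$, which is non-zero. Since $\pi_1(M)=\pi_1(M_0)$, this copy of $S^1\times S^2$ lifts to the universal cover of $M$. The Hurewicz map of a simply-connected space is onto in degree three, so $w$ is spherical. This proves (ii).
\end{proof}

In the second setting $Y\subset\CP^4$ is a smooth cubic threefold with hyperplane class $H$. Its lines form a smooth projective surface $F$, and each line $L$ has $H^1(N_{L/Y})=0$. The cylinder map $\Psi:H^3(Y)\to H^1(F)$ is an isomorphism of ten-dimensional spaces \cite{CG}. Let $S$ be the tautological bundle on $F$, so that $\ell=c_1(S^*)$ is the ample Pl\"ucker class. By the Hard Lefschetz theorem, the pairing
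\begin{equation}\label{eq:SWpairing}
(\zeta,\zeta')\longmapsto\int_F\Psi(\zeta)\,\Psi(\zeta')\,\ell
\end{equation}
is non-degenerate. This is the pairing used in \cite{SW}.

For general linear forms $l_0,l_1$, the hypersurface
\[
X=\{t_0l_0+t_1l_1=0\}\subset Y\times\CP^1
\]
is the blow-up of $Y$ along the plane cubic $C=\{l_0=l_1=0\}$. Its anticanonical bundle is $\cO(1,1)$, so it is Fano.

\begin{lem}\label{lem:cubic}
Let $\omega$ be a K\"ahler form in the class $c_1(X)$, and $A$ the class of a line in a fibre of $X\to\CP^1$. Then $A$ is minimal, and conditions (i) and (ii) hold.
\end{lem}

\begin{proof}
We have $\omega(A)=c_1(A)=1$. The class $b=H-E$ is pulled back from $\CP^1$, so $b(A)=0$ and $b^2=0$. This proves (i).

The spheres in class $A$ are the lines $L\times\{t\}$ contained in $X$. They form the zero set of the section $t_0l_0+t_1l_1$ of $S^*\boxtimes\cO(1)$ over $F\times\CP^1$. As $l_0,l_1$ vary these sections generate the bundle, so a general one is transverse to zero. Consider the normal sequence
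\[
0\to N_{L/X}\to N_{L/Y}\oplus\cO_L\to\cO_L(1)\to0 .
\]
It identifies $H^1(N_{L/X})$ with the cokernel of the derivative of that section. So all these spheres are regular.

The class of $\cM_A$ is dual to $c_2(S^*\boxtimes\cO(1))$, which pushes forward to $\ell$ on $F$. Hence the restriction of $Q_A$ to $q^*H^3(Y)$ is the pairing \eqref{eq:SWpairing}. The subspace $q^*H^3(Y)$ has codimension $b_1(C)=2$ in $H^3(X)$, so $\dim\ker Q_A\leq2$. It follows that $q_!(\ker Q_A)$ is a proper subspace of $H^3(Y)$. Since $Y$ is simply-connected, all of $H_3(Y;\bZ)$ is spherical, and (ii) follows.
\end{proof}

\subsection{Conic bundles over a braid}

We begin with a local model. Give lines in projective space area one under $\FS$, and normalise $dd^c$ so that $\FS=dd^c\log\|\cdot\|^2$. Let $\omega_{\bC}$ be the standard area form on $\bC$, and $\Delta=\{|z|\leq2\}$. Let $N$ be the blow-up of $\Delta\times\CP^1$ at $(0,[1:0])$. The fibre of $N$ over $z=0$ is the union of the exceptional sphere $e$ and a second $(-1)$-sphere $e'$.

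\begin{lem}\label{lem:model}
For large $K$, there is a K\"ahler form $\omega_N$ on $N$ which equals $K\omega_{\bC}+2\FS$ near $\partial N$ and gives both $e$ and $e'$ area one.
\end{lem}

\begin{proof}
The map $\Phi(z,[w_0:w_1])=[zw_0:zw_1:w_1]$ extends to $N$. Together with the blow-down, it embeds $N$ in $\Delta\times\CP^1\times\CP^2$. Away from $e$,
\[
\Phi^*\FS=\FS+dd^c\psi,\qquad\psi=\log\Bigl(|z|^2+\frac{|w_1|^2}{|w_0|^2+|w_1|^2}\Bigr).
\]
Take $\chi:\Delta\to[0,1]$ equal to $1$ for $|z|\leq1$ and to $0$ near $\partial\Delta$. Set $\Omega=2\FS+dd^c(\chi\psi)$.

Over $|z|\leq1$ we have $\Omega=\FS+\Phi^*\FS$, which extends smoothly over $e$ and is positive on $\ker dz$. Over $|z|\geq1$, the restriction of $\Omega$ to a fibre is $(2-\chi)\FS+\chi\Phi^*\FS$, which is also positive. By compactness, $\omega_N=K\omega_{\bC}+\Omega$ is K\"ahler for large $K$. Finally, $\Phi$ maps $e$ isomorphically to a line, and a fibre has area two.
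\end{proof}

Let $B$ and $T$ be as in Theorem \ref{thm:nonsymp}, and take an integral K\"ahler form $\omega_B$. The torus $T$ has trivial normal bundle. After multiplying $\omega_B$ by a large integer, we may identify a neighbourhood of $T$ with
\[
T\times D,\qquad D=\{|z|<15\},\qquad\omega_B=dt\wedge dy+K\omega_{\bC}.
\]
Here $t\in\bR/\bZ$ and $y$ are circle coordinates on $T$.

Choose a function $h$ of $|z|$ which is constant for $|z|\leq3$, equals $\pi K|z|^2$ near the annulus $4\leq|z|\leq8$, and vanishes for $|z|\geq9$. For real $k$ put
\[
\omega_{B,k}=\omega_B-k\,dh\wedge dt .
\]
These forms are cohomologous, and they are symplectic since $\omega_{B,k}^2=\omega_B^2$. For $k\in\bZ$ define three disjoint embeddings $T\times\Delta\to T\times D$ by
\[
\iota_1(t,y,z)=(t,y,z),\quad
\iota_2(t,y,z)=(t,y,e^{2\pi ikt}(6+z)),\quad
\iota_3(t,y,z)=(t,y,12+z).
\]
Each pulls $\omega_{B,k}$ back to $dt\wedge dy+K\omega_{\bC}$. For $\iota_2$, the rotation adds $\pi Kk\,d|z'|^2\wedge dt$, where $z'=6+z$, and the term involving $h$ cancels this. Let $U_j$ be the image of $\iota_j$ and $C_j=\iota_j(T\times\{0\})$. The torus $C_2$ winds $k$ times around $C_1$.

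Starting from $(B\times\CP^1,\ \omega_{B,k}+2\FS)$, replace each $U_j\times\CP^1$ by $(T\times N,\ dt\wedge dy+\omega_N)$. Call the result $(X_k,\omega_k)$. It is the blow-up along the three curves $C_j\times\{[1:0]\}$, with exceptional divisors $E_j\cong T\times e$, and
\begin{equation}\label{eq:class}
[\omega_k]=[\omega_B]+2[\FS]-E_1-E_2-E_3 .
\end{equation}
In particular $[\omega_k]$ is integral.

Choose an $\omega_{B,k}$-tame almost complex structure on $B$ which is the product complex structure on each $U_j$. It induces an $\omega_k$-tame structure $J_k$ on $X_k$. This is integrable on the three copies of $T\times N$, and the projection $X_k\to B$ is holomorphic.

\begin{lem}\label{lem:unbraid}
There are diffeomorphisms from the $X_k$ to the threefold $X$ of Theorem \ref{thm:nonsymp}, under which the $\omega_k$ become cohomologous and deformation equivalent to a K\"ahler form.
\end{lem}

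\begin{proof}
The form $\omega_k$ tames $J_k$, so it is deformation equivalent to a small blow-up form. We now move the centres.

First slide $C_j\times\{[1:0]\}$ to $C_j\times\{x_j\}$. The centres stay disjoint, because the $C_j$ are disjoint in $B$. Next, each $C_j$ is a graph $z=z_j(t)$, and we contract it linearly to $T\times\{0\}$. The centres stay disjoint, because the $x_j$ are distinct. They stay symplectic, because $\omega_{B,k}$ restricts to $dt\wedge dy$ on any graph $z=z(t)$. Finally deform $\omega_{B,k}$ linearly to $\omega_B$.

Blowing up this family gives the diffeomorphism and the deformation. The diffeomorphism preserves the classes $E_j$ and those pulled back from $B\times\CP^1$, so \eqref{eq:class} gives the same class on $X$ for every $k$.
\end{proof}

\begin{prop}\label{prop:linking}
The set $\cG(X_k,\omega_k)$ contains the subgroup $k\bZ$.
\end{prop}

\begin{proof}
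Let $e_j,e_j'$ be the classes of $e,e'$ in the $j$th copy of $T\times N$. They are minimal. A $J_k$-sphere in one of these classes has constant projection to $B$, so is a component of a fibre over $C_j$. Its normal bundle is $\cO\oplus\cO(-1)$, so it is regular. Hence each of the six moduli spaces is a copy of $T$, and $D_{e_j}=E_j$. We use the quadruple
\[
\mathbf A=(e_1,e_1',e_2,e_3),\qquad b=E_2,\quad c=E_3 .
\]
Both $b$ and $c$ vanish on $e_1$ and $e_1'$.

Since $H^3(B\times\CP^1;\bZ)=0$, the group $H^3(X_k;\bZ)$ is the sum of three copies of $H^1(T;\bZ)$. The $j$th copy consists of the classes $\alpha E_j$, supported near $E_j$. The maps $\kappa_{e_1}$ and $\kappa_{e_1'}$ vanish on the second and third copies. Since $E_1\cdot e_1=-1$ and $E_1\cdot e_1'=1$, on the first copy we have
\begin{equation}\label{eq:kappa}
\kappa_{e_1}(\alpha E_1)=-\alpha,\qquad\kappa_{e_1'}(\alpha E_1)=\alpha .
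\end{equation}
So $Q_{e_1}=Q_{e_1'}\neq0$.

Next we find $\eta$. Choose forms on $N$ as follows, all vanishing near $\partial N$. Let $\hat e$ be a closed two-form dual to $e$, and let $\upsilon$ be the pullback of a two-form on $\Delta$ with integral one. Since $\int_N\hat e^2=-1$, there is a three-form $\xi$ with
\[
\hat e^2=-\upsilon\wedge\FS+d\xi .
\]
Pull these forms back to the $j$th copy of $T\times N$ and extend by zero, giving $\hat e_j,\upsilon_j,\xi_j$. We regard $\upsilon_j$ as a form on $B$, supported in $U_j$. The forms $\upsilon_2$ and $\upsilon_3$ both represent the Thom class in $H^2_c(T\times D)\cong\bR$. So $\upsilon_3-\upsilon_2=d\nu$, for a one-form $\nu$ compactly supported in $T\times D$. Then
\[
\eta=\nu\wedge\FS+\xi_2-\xi_3\qquad\text{satisfies}\qquad d\eta=\hat e_2^2-\hat e_3^2 .
\]
In particular $b^2=c^2$, and $\mathbf A$ is admissible.

On the two families over $C_1$, the forms $\hat e_2,\hat e_3,\xi_2,\xi_3$ vanish. We may therefore take $\rho=\rho'=0$ in \eqref{eq:hopf}. The spheres $e$ and $e'$ have degrees zero and one over $\CP^1$, so
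\[
\mathfrak h_{e_1}=0,\qquad\mathfrak h_{e_1'}=[\nu|_{C_1}] .
\]

To find the periods of $\nu$, let $\gamma\subset T$ be a circle and apply Stokes' theorem to the annulus $\gamma\times(-15,0]\subset T\times D$. This annulus misses $U_3$. If $\gamma$ is the $y$-circle at $t=0$, it also misses $U_2$. If $\gamma$ is a $t$-circle, it meets $C_2$ with intersection number $\pm k$. Hence $[\nu|_{C_1}]=\pm k\,[dt]$. By \eqref{eq:kappa},
\[
I_{e_1}(\alpha E_1)-I_{e_1'}(\alpha E_1)=\mp k\int_T dt\wedge\alpha ,
\]
and both terms vanish on the other two summands. As $\alpha$ runs over $H^1(T;\bZ)$, these numbers fill out $k\bZ$.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
Case (a) follows from Lemma \ref{lem:cubic} and Proposition \ref{prop:twist}.

In case (b), let $C_1$ be the elliptic quartic and $C_2$ the line. They are the base loci of a pencil of quadrics and a pencil of planes. The two pencils embed $X$ in $\CP^3\times\CP^1\times\CP^1$, and
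\[
c_1(X)=H+(2H-E_1)+(H-E_2)
\]
is the restriction of $\cO(1,1,1)$. So $X$ is indeed Fano. The fibres of $E_1$ have area one, and $\PD[C_2]=H^2$. Lemma \ref{lem:exceptional} and Proposition \ref{prop:twist} now apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $(M_0,\omega_0)$ be the given manifold. Perturb and rescale $\omega_0$ to a form $\omega_0'$ with integral class $a$. The class $\PD(a^{n-1})$ has positive area, and is represented by a map of a closed connected surface. Adding a handle which maps to a point, we may assume that the surface has a non-separating loop with null-homotopic image. Lemma \ref{lem:loops}(1) gives two disjoint curves $C_1,C_2$ in this homotopy class.

Blow up both curves, and let $\beta_1,\beta_2$ be as in Section \ref{sec:moving}. For a large integer $m$, the form $\omega=m\,\omega_0'+\beta_1+\beta_2$ tames $J$ and is integral. It gives the lines in $E_1$ area one. Now apply Lemma \ref{lem:exceptional} and Proposition \ref{prop:twist}.

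The curves can also be taken symplectic for $\omega_0$ itself. To do so, construct them for $\omega_0$ in the rational direction $a^{n-1}$, and use the deformation from $\omega_0$ to $\omega_0'$: the parametric h-principle and general position carry the two disjoint curves along it, provided the perturbation is small enough that their area stays positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonsymp}]
By Lemma \ref{lem:unbraid} we may regard the $\omega_k$, $k\geq1$, as cohomologous forms on $X$, all deformation equivalent to a K\"ahler form. By Propositions \ref{prop:invariant} and \ref{prop:linking}, the invariant $\cG(X,\omega_k)$ is a finite set which contains $k\bZ$. So each symplectomorphism class contains only finitely many of the $\omega_k$. An infinite subsequence is therefore pairwise non-symplectomorphic.

Suppose $\omega_k$ is K\"ahler for some complex structure. Its class is integral, so it defines a polarised projective threefold. The Hilbert polynomial is determined by $[\omega_k]$ and the Chern classes, and so does not depend on $k$. By Matsusaka's theorem \cite{Ma}, smooth polarised varieties with a given Hilbert polynomial lie in finitely many connected families. By Moser's theorem each family gives one symplectomorphism type. Hence only finitely many $\omega_k$ are K\"ahler.
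\end{proof}

The diffeomorphisms of Theorem \ref{thm:fano} are fragile in the following sense.

\begin{cor}
Let $X$ and $f$ be as in Theorem \ref{thm:fano}. Then $f$ preserves the homotopy class of the complex structure, and is isotopic to a symplectomorphism of a small blow-up form. No non-zero power of $f$ is isotopic to a symplectomorphism of the monotone form.
\end{cor}

\begin{proof}
The family of small blow-up forms on the fibres of $X_f$ has constant cohomology class. By Moser's theorem its monodromy can be chosen symplectic. The forms $\omega$ and $f^*\omega$ are deformation equivalent, so the almost complex structures they tame are homotopic. The last statement was shown in the proof of Proposition \ref{prop:twist}.
\end{proof}

\begin{rmk}\label{rmk:limit}
The construction for Theorem \ref{thm:nonsymp} uses a curve $C_1$ of positive genus in the base, disjoint from two disjoint homologous curves. This cannot happen in a monotone four-manifold. There $C_1^2>0$ by adjunction, and $b^+=1$, so any curve disjoint from $C_1$ has negative square. The method therefore does not decide whether a Fano threefold can carry a monotone form which is not symplectomorphic to a K\"ahler form.
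\end{rmk}

\end{document}
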